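\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\pr}{\partial}

\begin{document}

\title[Codimension four up to the boundary]{The codimension four theorem on manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the codimension four theorem of Cheeger and Naber to Riemannian $n$-manifolds with boundary. We assume an $L^p$-bound on the Ricci curvature with $p>n/2$, an $L^q$-bound on the second fundamental form with $q>n-1$, and a lower bound on the volume of balls. No convexity, injectivity radius or intrinsic control of the boundary is needed. The singular set of a limit has dimension at most $n-4$ and meets the boundary in dimension at most $n-5$. Both bounds are optimal. In dimension four no singularity forms at the boundary, and a volume bound leaves only finitely many diffeomorphism types.

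The proof combines a blow-up argument in harmonic coordinates with doubling. It rests on a codimension four theorem for closed manifolds whose Ricci curvature is bounded only in an $L^1$-Morrey norm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We address the following problem.

\medskip
\emph{A compact Riemannian $n$-manifold has bounded Ricci curvature, its boundary has bounded second fundamental form, and none of its balls is collapsed. How large is the set where almost Euclidean coordinates of a definite size fail to exist, and how much of this set lies on the boundary?}
\medskip

For closed manifolds the answer is the codimension four theorem of Cheeger and Naber \cite{CN}. We first give the answer with boundary in qualitative form. The quantitative form is in Section \ref{sec:main}.

\begin{theorem}[Regularity up to the boundary, version 1]\label{thm:v1}
Let $n\geq3$, $n/2<p\leq\infty$, $n-1<q\leq\infty$ and $v,\Lambda>0$. Consider the compact Riemannian $n$-manifolds $M$ with boundary such that, for all $x\in M$ and $r\leq1$,
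\begin{equation}\label{eq:hyp}
\|\Ric\|_{L^p(B_1(x))}+\|\Theta\|_{L^q(\pr M\cap B_1(x))}\leq\Lambda,\qquad |B_r(x)|\geq vr^n,
\end{equation}
where $\Theta$ is the second fundamental form of $\pr M$. Every pointed sequence $M_i$ in this class has a subsequence with a Gromov--Hausdorff limit $X$, along which $\pr M_i$ converges to a closed set $X_\pr\subset X$. There is a closed set $S\subset X$ with the following properties.
\begin{enumerate}
\item {\bf Regular part.} $X\setminus S$ is a $C^1$-manifold with boundary $X_\pr\setminus S$ and with a H\"older continuous metric. The metrics of $M_i$ converge to it locally uniformly, modulo diffeomorphisms.
\item {\bf Singular part.} $\dim S\leq n-4$ and $\dim(S\cap X_\pr)\leq n-5$, where sets of negative dimension are empty.
\end{enumerate}
Moreover, we have:
\begin{enumerate}
\item[(3)] {\bf Finiteness.} If $n=4$, the members of the class with volume at most $V$ represent finitely many diffeomorphism types.
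\end{enumerate}
\end{theorem}

If $\pr M$ is convex and $\Ric$ is bounded, the Bishop--Gromov inequality gives the volume condition in \eqref{eq:hyp} from bounds on the total volume and the diameter. The finiteness theorem of \cite{CN} therefore has the following counterpart.

\begin{corollary}
There are finitely many diffeomorphism types of compact $4$-manifolds with $|\Ric|\leq\Lambda$, $0\leq\Theta\leq\Lambda$, volume at least $v$ and diameter at most $D$.
\end{corollary}

Appendix \ref{sec:ex} shows that the two dimensions in (2) and the range of $q$ are optimal. It also shows that, without the volume condition, even precompactness fails.

\subsection{Earlier work}

For closed manifolds, Anderson \cite{And} bounded the harmonic radius by a blow-up argument, and Anderson and Cheeger \cite{AC} proved finiteness under an additional $L^{n/2}$-bound on the curvature tensor. Cheeger and Naber \cite{CN} proved the codimension four theorem and, in dimension four, removed that additional bound. Jiang and Naber \cite{JN} obtained the endpoint estimates. For $L^p$-bounds on the Ricci curvature see \cite{PW,TZ,Qian}, and for related finiteness and regularity results see \cite{JW,Bam}. Carron, Mondello and Tewodrose \cite{CMT1,CMT2} developed the Cheeger--Colding theory under Kato bounds.

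For manifolds with boundary, the known results on almost Euclidean coordinates use more than ambient Ricci curvature and volume. Kodani \cite{Kod} and Knox \cite{Knox} bound the sectional curvature. Anderson, Katsuda, Kurylev, Lassas and Taylor \cite{AKKLT} bound the Ricci curvatures of $M$ and $\pr M$, the Lipschitz norm of the mean curvature, and three injectivity radii. Liu \cite{Liu} treats hyperk\"ahler $4$-manifolds whose boundary geometry is controlled. Czimek \cite{Cz} assumes only $\Ric\in L^2$, $\Theta\in L^4$ and a volume bound, but works in dimension three, where the Ricci tensor is the full curvature. Under a lower Ricci bound and convexity, Bru\`e, Naber and Semola \cite{BNS} show that limits are topological manifolds with boundary away from codimension two.

To our knowledge, parts (2) and (3) of Theorem \ref{thm:v1} were open for $n\geq4$ even for Einstein metrics with $0\leq\Theta\leq\Lambda$. We do not prove an endpoint estimate as in \cite{JN}: our covering bounds lose an arbitrarily small power, as those of \cite{CN} do.

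\subsection{Doubling and reflected harmonic coordinates}

We start from the strategy of \cite{Cz}. There one blows up where boundary-adapted harmonic coordinates degenerate, improves the convergence by elliptic estimates, and shows that the limit is trivial by doubling it. Two changes are needed in higher dimensions.

First, the coordinates of \cite{Cz} are harmonic on $\pr M$ itself. They are controlled through a trace estimate for the Gauss curvature of $\pr M$. For $n\geq4$ the Gauss equation gives only the scalar curvature of $\pr M$, which is not enough. We use harmonic functions with
\begin{equation}\label{eq:bc}
\pr_\nu u^1=\dots=\pr_\nu u^{n-1}=0,\qquad u^n=0\qquad\text{on }\pr M.
\end{equation}
They extend by reflection to harmonic functions on the double.

Second, blow-up limits can now be singular, so we double before taking the limit. The Ricci curvature of the double contains a measure on $\pr M$ of size $|\Theta|$. This measure has no sign and lies in no $L^p$, so \cite{CN} does not apply. It does satisfy a Morrey bound, and we prove the codimension four theorem under that bound. The reflection then gains one further codimension, because $S^3$ is the only spherical $3$-manifold that is a double.

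The Morrey bound requires an estimate for the area of $\pr M$, which is not among our hypotheses. We obtain it from the regularity theorem itself, by induction on the scale.

Several tools are borrowed. The conformal change in Lemma \ref{lem:conf} is from \cite{CMT2}. The slicing argument and the exclusion of $\R P^2$ are from \cite{CN}. Proving a transformation lemma by compactness follows \cite{CJN}, the covering argument follows \cite{CN13}, and the treatment of necks follows \cite{AC}.

\subsection{Overview of the paper}
Section \ref{sec:pre} collects definitions and known results, and Section \ref{sec:main} states the quantitative theorem. Sections \ref{sec:conv}--\ref{sec:rig} concern closed manifolds with a Morrey bound and treat convergence, harmonic charts and rigidity in turn. The main result is proved in Section \ref{sec:proof}, and finiteness in Section \ref{sec:fin}.

\section{Notation, definitions and prerequisites}\label{sec:pre}

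\subsection{Basic notation}
Manifolds are smooth and connected, of dimension $n\geq3$. Balls refer to the length metric. We write $|U|$ for the volume of $U$ and
\[
\vt(x,r):=\frac{|B_r(x)|}{\omega_nr^n},
\]
where $\omega_n$ is the volume of the Euclidean unit ball. The \emph{density} at $x$ is $\lim_{r\to0}\vt(x,r)$. For a map $u=(u^1,\dots,u^k)$ we put
\[
h_u:=\big(\langle\nabla u^a,\nabla u^b\rangle\big)_{a,b}.
\]
We fix $v>0$ and $\alpha\in(0,1]$ and set $\beta:=\alpha/2$. Constants $C,c>0$ depend only on $n,v,\alpha$ unless we say otherwise. We pass to subsequences without changing notation.

\subsection{Mirrors and harmonic charts}
A closed manifold $N$ is \emph{mirrored} if it has an isometric involution $\iota$ whose fixed set $F$ is a hypersurface dividing $N$ into two halves that $\iota$ interchanges. The double $\hat M$ of a compact manifold $M$ with boundary is mirrored, with $F=\pr M$. Its metric is Lipschitz in Fermi coordinates.

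\begin{definition}\label{def:chart}
An \emph{$\eps$-chart} on a ball $B_r(x)$ of a closed manifold or of a double is a harmonic map $u:B_r(x)\to\R^n$ such that
\begin{itemize}
\item[(h1)] $(1-\eps)d(y,z)\leq|u(y)-u(z)|\leq(1+\eps)d(y,z)$ for all $y,z\in B_r(x)$,
\item[(h2)] $\sup|h_u-I|+r^\beta[h_u]_{C^{0,\beta}}\leq\eps$,
\item[(h3)] in the mirrored case, if $x\in F$, then $u^1,\dots,u^{n-1}$ are even and $u^n$ is odd under $\iota$.
\end{itemize}
We let $r_\eps(x)$ be the supremum of the radii for which an $\eps$-chart exists. For $x\in M$ it is computed in $\hat M$.
\end{definition}

Note that $h_u$ is the inverse metric in the coordinates $u$. At a point of $\pr M$, an $\eps$-chart restricts to a half-space chart of $M$ that satisfies \eqref{eq:bc}.

\subsection{Facts on $\RCD$ spaces}
We use the following results on $\RCD(K,m)$ spaces with $m<\infty$.
\begin{itemize}
\item[(R1)] They satisfy the Bishop--Gromov and local Poincar\'e inequalities. They carry cut-off functions with bounded gradient and Laplacian \cite{MN}. The condition is stable under pointed measured Gromov--Hausdorff convergence.
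\item[(R2)] If $u$ is harmonic on $B_r$ and $Kr^2\geq-1$, then $\sup_{B_{r/2}}|\nabla u|^2\leq C(m)\fint_{B_r}|\nabla u|^2$. If $K=0$, an entire harmonic function that is nonnegative or has sublinear growth is constant \cite{Jia}.
\item[(R3)] Along a convergent sequence of spaces, locally uniformly bounded harmonic functions subconverge to a harmonic function, locally uniformly and strongly in $W^{1,2}_{loc}$. Every entire harmonic function on the limit is such a limit on any given ball \cite{AH}.
\item[(R4)] If $K=0$ and $w$ is an entire harmonic function with $|\nabla w|=1$, then the space splits as $\R\times X'$, with $w$ as the first coordinate \cite{Gig,ABS}.
\item[(R5)] Let $(X,d,\HH^n)$ be $\RCD(0,n)$. Then $\vt(x,\cdot)$ is nonincreasing and at most $1$, and almost every point has density $1$. If $\vt(x,r)=1$ for all large $r$, then $X=\R^n$. If $\vt(x,\cdot)$ is constant, then $X$ is a metric cone with vertex $x$ \cite{DG1,DG2}. By the splitting theorem, a cone can be written as $\R^m\times C(Y)$ so that its vertices form the subspace $\R^m\times\{o\}$. Tangent cones at all other points split off $\R^{m+1}$.
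\end{itemize}

\subsection{Kato bounds}
Let $P_t$ be the heat semigroup of a closed manifold $(N,g)$, and put
\[
\kappa(T):=\sup_{x\in N}\int_0^TP_t|\Ric|(x)\,dt.
\]

\begin{lemma}[\cite{CMT2}]\label{lem:conf}
There are $\kappa_n,C_n>0$ with the following property. If $\kappa:=\kappa(T)\leq\kappa_n$, there is a function $0\leq f\leq C_n\kappa$ such that $(N,e^{2f}g,e^{2f}\mathrm{vol}_g)$ is $\RCD(-C_n\kappa/T,\,n+C_n\kappa)$.
\end{lemma}

\begin{proof}
We may assume $\kappa>0$. Choose a smooth $W\geq|\Ric|$ with $\int_0^TP_tW\,dt\leq2\kappa$. Then $(T^{-1}-\Delta)^{-1}W\leq4\kappa$. With $\lambda=1/(8\kappa)$, a Neumann series gives a solution $1\leq\varphi\leq2$ of $\varphi=1+\lambda(T^{-1}-\Delta)^{-1}(W\varphi)$. The function $f=\lambda^{-1}\log\varphi$ satisfies
\[
\Delta f+\lambda|\nabla f|^2+W\leq\frac1{\lambda T}.
\]
The $m$-Bakry--\'Emery tensor of the weighted manifold equals
\[
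\Ric-(\Delta f)g-\frac{(m-2)(n-2)}{m-n}\,df\otimes df.
\]
Choose $m$ so that the last coefficient is $\lambda$. Then $m-n\leq C_n\kappa$, and the tensor is at least $-8\kappa T^{-1}g$.
\end{proof}

This change preserves the Dirichlet energy. It therefore preserves harmonic functions, and it multiplies the Laplacian by $e^{-2f}$.

We also use the volume convergence theorem of \cite{CMT1} in the following special case.
\begin{itemize}
\item[(R6)] Let $(N_i,x_i)$ be closed $n$-manifolds with a pointed Gromov--Hausdorff limit $X$. Suppose that $\kappa(t)\leq At^a$ for $t\leq T$ and that $|B_{\sqrt T}(x_i)|\geq b$, where $A,a,b,T>0$ are fixed. Then the volume measures converge to $\HH^n$ on $X$.
\end{itemize}

\section{The precise version of the main result}\label{sec:main}

For a compact manifold $M$ with possibly empty boundary, define
\[
\mu(r):=\sup_{x\in M}\ r^{2-n}\Big(\int_{B_r(x)}|\Ric|+\int_{\pr M\cap B_r(x)}|\Theta|\Big).
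\]

\begin{theorem}[Regularity up to the boundary, version 2]\label{thm:v2}
Suppose that, for all $x\in M$ and $r\leq1$,
\begin{equation}\label{eq:morrey}
|B_r(x)|\geq vr^n,\qquad\mu(r)\leq\Lambda r^\alpha.
\end{equation}
Let $\eps,\gamma\in(0,1)$. There is $C=C(n,v,\alpha,\Lambda,\eps,\gamma)$ such that the following holds for all $x\in M$ and $r,s\leq1$.
\begin{enumerate}
\item {\bf Size of the irregular set.} The set $\{r_\eps<s\}\cap B_1(x)$ is covered by at most $Cs^{4-n-\gamma}$ balls of radius $s$. Its intersection with $\pr M$ is covered by at most $Cs^{5-n-\gamma}$ such balls.
\item {\bf Volume and area.} $|B_r(x)|\leq Cr^n$ and $\HH^{n-1}(\pr M\cap B_r(x))\leq Cr^{n-1}$.
\item {\bf Dimension four.} If $n=4$, then $r_\eps\geq1/C$ at every point of $\pr M$.
\end{enumerate}
\end{theorem}

By (1) and (2), for every $a<4$ the function $r_\eps^{-a}$ has uniformly bounded integral both over $B_1(x)$ and over $\pr M\cap B_1(x)$. So no integrability is lost in passing to the boundary.

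\begin{proposition}\label{prop:LpLq}
The bounds \eqref{eq:hyp} imply \eqref{eq:morrey} with
\[
\alpha=\min\Big\{2-\frac np,\ 1-\frac{n-1}q\Big\}
\]
and with a new constant $\Lambda$ that depends only on $n,p,q,v$ and the old one.
\end{proposition}

\section{Convergence of closed manifolds with a Morrey bound}\label{sec:conv}

\begin{definition}
$\NN(\delta,R)$ is the class of closed $n$-manifolds such that, for all points $x$ and all $r\leq R$,
\[
|B_r(x)|\geq vr^n,\qquad r^{2-n}\int_{B_r(x)}|\Ric|\leq\delta_r:=\delta\,(r/R)^\alpha.
\]
\end{definition}

We have $\NN(\delta,R)\subset\NN(\delta_r,r)$ for $r\leq R$. Multiplying distances by $\lambda$ maps $\NN(\delta,R)$ to $\NN(\delta,\lambda R)$.

\begin{proposition}\label{prop:kato}
There is $\delta_0=\delta_0(n,v,\alpha)>0$ such that, for $N\in\NN(\delta,R)$ with $\delta\leq\delta_0$ and for $s\leq r\leq R$,
\begin{gather}
r^2P_{r^2}|\Ric|\leq C\delta_r,\qquad\kappa(r^2)\leq C\delta_r,\label{eq:kato}\\
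\vt(x,s)\geq(1-C\delta_r)\,\vt(x,r).\label{eq:mono}
\end{gather}
In particular $\vt(x,r)\leq2$.
\end{proposition}

\begin{proof}
Let $T\leq R^2$ be maximal with $\kappa(T)\leq\kappa_n$. By Lemma \ref{lem:conf} and (R1), $(N,g)$ satisfies the doubling and Poincar\'e inequalities up to scale $\sqrt T$, with dimensional constants. Hence, for $r^2\leq T$, the heat kernel at time $r^2$ is at most $Cr^{-n}e^{-d^2/(Cr^2)}$, see \cite{SC}. Also, a ball of radius $jr$ is covered by $e^{Cj}$ balls of radius $r$. Summing over $j$ gives $r^2P_{r^2}|\Ric|\leq C\delta_r$, and integrating in time gives $\kappa(r^2)\leq C\delta_r$. For small $\delta_0$ this yields $\kappa(T)<\kappa_n$. Thus $T=R^2$, which proves \eqref{eq:kato}.

Now apply Lemma \ref{lem:conf} with $T=r^2$. Distances and volumes change by a factor $1+O(\delta_r)$. So the Bishop--Gromov inequality of the weighted manifold gives \eqref{eq:mono} for $s\in[r/2,r]$. The general case follows by iteration, since $\sum_j\delta_{2^{-j}r}\leq C\delta_r$. Letting $s\to0$ gives the last claim.
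\end{proof}

By Lemma \ref{lem:conf}, the gradient estimate and the cut-off functions of (R1) and (R2) are available on $(N,g)$ at scales up to $R$. Pointed sequences in $\NN(\delta_0,R)$ are precompact, and volumes converge by (R6).

\begin{definition}
A pointed sequence $N_i\in\NN(\delta_i,R_i)$ is \emph{flattening} if $\delta_i\to0$ and $R_i\to\infty$. We denote by $\LL$ the class of limits of flattening sequences.
\end{definition}

Along a flattening sequence, apply Lemma \ref{lem:conf} with $T=R_i^2$. The conformal factors tend to $1$ uniformly. Hence every $X\in\LL$, with the measure $\HH^n$, is an $\RCD(0,n)$ space with $|B_r|\geq vr^n$ for all $r$, and (R3) applies to the sequence.

If a sequence in $\NN(\delta_0,R)$ is magnified by factors that tend to infinity, it becomes flattening. By a diagonal argument, $\LL$ is closed under rescaling and pointed limits. It also contains the tangent cones of all limits of sequences in $\NN(\delta_0,R)$. By \eqref{eq:mono} and (R5), these tangent cones are metric cones.

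\section{Existence of harmonic charts}\label{sec:charts}

\subsection{A transformation lemma}
Let $u=(u^1,\dots,u^k)$ be harmonic, and put $G(x,r):=\fint_{B_r(x)}h_u$. If $G=G(x,r)$ is invertible, let $A=A(x,r)$ be the lower triangular matrix with positive diagonal such that $AGA^t=I$, and put
\[
E(x,r):=\fint_{B_r(x)}|Ah_uA^t-I|.
\]
Otherwise put $E(x,r)=\infty$. If $B_s(y)\subset B_r(x)$ and $r\leq R$, the volume bounds give
\begin{equation}\label{eq:compare}
|A(x,r)G(y,s)A(x,r)^t-I|\leq\fint_{B_s(y)}|A(x,r)h_uA(x,r)^t-I|\leq C\Big(\frac rs\Big)^nE(x,r).
\end{equation}

For $\ell\leq k$ let $\omega_\ell=du^1\wedge\dots\wedge du^\ell$ and $J_\ell=|\omega_\ell|$. A lower triangular change of $u$ multiplies $J_\ell$ by a constant. Kato's inequality $\Delta J_\ell\geq-|\nabla^*\nabla\omega_\ell|$ shows that $\Delta J_\ell$ is a signed measure.

\begin{lemma}\label{lem:trans}
For every sufficiently small $\tau>0$ there is $\eta>0$ with the following property. Let $N\in\NN(\eta,1)$, let $u$ be harmonic near $\overline{B_1(x)}$ with $E(x,1)\leq\eta$, and let $0<r_0\leq1$. Assume one of the following:
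\begin{itemize}
\item[(a)] $\vt(x,r)\geq1-\eta$ for all $r\in[r_0,1]$;
\item[(b)] $r^2|\Delta J_\ell|(B_r(x))\leq\eta\int_{B_r(x)}J_\ell$ for all $r\in[r_0,1]$ and all $\ell\leq k$.
\end{itemize}
Then $E(x,r)\leq\tau$ for all $r\in[r_0,1]$.
\end{lemma}

\begin{proof}
Suppose that this fails for a sequence $\eta_i\to0$. Let $r_i$ be the largest radius with $E(x_i,r_i)=\tau$. By \eqref{eq:compare} it exists and tends to $0$. Rescale so that $r_i$ becomes $1$. We obtain a flattening sequence, with limit $(X,x)$. Let $w_i$ be the affine lower triangular transform of $u_i$ with $w_i(x_i)=0$ and $\fint_{B_1}h_{w_i}=I$.

Iterating \eqref{eq:compare} and using (R2), we get $|\nabla w_i|\leq C\rho^{C\tau}$ on $B_\rho(x_i)$ for $1\leq\rho\leq1/(2r_i)$. We assume $C\tau<1$. By (R3), the $w_i$ converge to an entire harmonic map $w$ with the same gradient bound and with
\begin{equation}\label{eq:contra}
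\fint_{B_1(x)}h_w=I,\qquad\fint_{B_1(x)}|h_w-I|=\tau.
\end{equation}
We show that $h_w$ is constant, which contradicts \eqref{eq:contra}.

In case (a), $X=\R^n$ by (R5). The map $w$ has subquadratic growth, so it is linear.

In case (b), fix $\rho\geq1$ and $\ell$. The functions $J_\ell(w_i)$ are uniformly bounded on $B_\rho$, and $|\Delta J_\ell(w_i)|(B_\rho)\to0$. Let $H_i$ be the harmonic function on $B_\rho$ with the boundary values of $J_\ell(w_i)$. Then
\[
\int_{B_\rho}|\nabla(J_\ell(w_i)-H_i)|^2\leq2\sup_{B_\rho}J_\ell(w_i)\cdot|\Delta J_\ell(w_i)|(B_\rho)\to0.
\]
By the Poincar\'e inequality and (R3), $J_\ell(w)$ is harmonic on $X$. It is nonnegative, so it is constant by (R2).

We now show by induction on $\ell$ that $w^1,\dots,w^\ell$ are the coordinates of a Euclidean factor. Suppose that $X=\R^{\ell-1}\times X'$ with coordinates $w^1,\dots,w^{\ell-1}$. The difference between $w^\ell$ and any of its translates in $\R^{\ell-1}$ is harmonic of sublinear growth, hence constant. So the derivatives of $w^\ell$ along $\R^{\ell-1}$ are constant, and they vanish by \eqref{eq:contra}. Therefore $w^\ell$ is a function on $X'$ and $|\nabla w^\ell|=J_\ell(w)$ is constant. The constant is $1$ by \eqref{eq:contra}, and (R4) completes the induction. Thus $h_w=I$.
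\end{proof}

\subsection{Charts from almost maximal volume}
Let $u=(u^1,\dots,u^n)$ be harmonic and let $h=h_u$. We have
\begin{gather}
\Delta h^{ab}=2\langle\Hess u^a,\Hess u^b\rangle+2\Ric(\nabla u^a,\nabla u^b),\label{eq:bochner}\\
2\Hess u^a(\nabla u^b,\nabla u^c)=\langle\nabla u^b,\nabla h^{ac}\rangle+\langle\nabla u^c,\nabla h^{ab}\rangle-\langle\nabla u^a,\nabla h^{bc}\rangle.\label{eq:chris}
\end{gather}
Hence there is $c_0=c_0(n)>0$ such that, wherever $|h-I|\leq c_0$,
\begin{equation}\label{eq:sub}
|\Delta h|\leq C(|\nabla h|^2+|\Ric|),\qquad\Delta|h-I|^2\geq|\nabla h|^2-C|\Ric|.
\end{equation}

\begin{proposition}\label{prop:eps}
For every $\eps>0$ there is $\eta(\eps)>0$ such that the following holds. If $N\in\NN(\eta(\eps),r)$, mirrored or not, and $\vt(x,r)\geq1-\eta(\eps)$, then $r_\eps(x)\geq\eta(\eps)r$.
\end{proposition}

\begin{proof}
Take counterexamples with $\eta_i\to0$, and rescale so that $\eta_ir_i=1/100$. The sequence is flattening. By \eqref{eq:mono} and inclusions of balls, its limit is $\R^n$, and $\vt(y,s)\geq1-o(1)$ uniformly for $y\in B_4(x_i)$ and $s\leq1$.

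Let $u=u_i$ be harmonic maps on $B_5(x_i)$ that converge to the identity of $\R^n$. If $x_i$ lies on a mirror, the involutions $\iota_i$ converge to some $\iota\in O(n)$. In that case we replace $u$ by $\frac12(u+\iota\circ u\circ\iota_i)$. By Lemma \ref{lem:trans}(a),
\begin{equation}\label{eq:allscales}
E(y,r)=o(1)\quad\text{uniformly for }y\in B_3(x_i),\ r\leq1.
\end{equation}

\noindent{\bf Step 1: $du$ is invertible on $B_3(x_i)$.} By \eqref{eq:compare} and \eqref{eq:allscales}, $G(y,r)\geq cr^{1/2}I$ for large $i$. If a nontrivial combination $\xi\cdot du$ vanished at $y$, smoothness would give $\xi^tG(y,r)\xi=O(r^2)$ as $r\to0$. This is impossible.

\smallskip
\noindent{\bf Step 2: pointwise control.} Say that $(y,r)$ is \emph{controlled} if the matrix $h:=A(y,r)h_uA(y,r)^t$ satisfies $|h-I|\leq c_0$ on $B_r(y)$. Suppose that this is the case. By \eqref{eq:kato}, the function $\psi=\int_0^{r^2}P_t|\Ric|\,dt$ satisfies
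\[
0\leq\psi\leq o(1),\qquad\Delta\psi\leq-|\Ric|+o(1)r^{-2}.
\]
So \eqref{eq:sub}, applied to $A(y,r)u$, gives $\Delta(|h-I|^2-C\psi)\geq-o(1)r^{-2}$. The mean value inequality and \eqref{eq:allscales} yield
\begin{equation}\label{eq:improve}
\sup_{B_{r/2}(y)}|h-I|=o(1).
\end{equation}

Now suppose that $(y,r)$ is controlled for every $y\in B_{2r}(z)$. By \eqref{eq:improve}, the quadratic forms $h_u(y)$ and $G(y,r)$ agree up to a factor $1+o(1)$. By \eqref{eq:compare} on $B_{4r}(z)$, so do $G(y,r)$ and $G(z,2r)$. Hence $(z,2r)$ is controlled for large $i$.

By Step 1 and uniform continuity, $(y,r)$ is controlled for all $y\in B_2(x_i)$ once $r$ is small enough, depending on $i$. By induction, $(y,r)$ is controlled for all larger dyadic $r\leq1/4$ and all $y\in B_{2-4r}(x_i)$. Since $G(x_i,1/4)\to I$, we conclude from \eqref{eq:improve} that $h_u=I+o(1)$ on $B_{1/8}(x_i)$.

\smallskip
\noindent{\bf Step 3: $u$ is a chart.} Lifting radial segments gives an inverse branch of $u$ through $x_i$, defined on the Euclidean ball of radius $1/10$ about $u(x_i)$. By uniqueness of lifts, its image contains $B_{1/11}(x_i)$. This proves (h1) on $B_{1/50}(x_i)$.

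If $x_i$ lies on a mirror, then $u\circ\iota_i=\iota\circ u$. So $\iota$ is conjugate to the differential of $\iota_i$ at $x_i$, which is a reflection in a hyperplane. After a rotation, (h3) holds.

\smallskip
\noindent{\bf Step 4: the H\"older norm.} Write $h=h_u$ in the chart $u$. For a Euclidean ball $D_\rho$ of radius $\rho\leq1/50$ with centre within $1/50$ of $u(x_i)$, put $e(\rho)=\int_{D_\rho}|\pr h|^2$. Testing the second inequality of \eqref{eq:sub} with a cut-off function gives $e(1/50)=o(1)$.

Let $\bar h$ be the Euclidean harmonic extension of $h|_{\pr D_\rho}$. Then $|h-\bar h|=o(1)$. The coefficients of $\Delta$ in divergence form are $I+o(1)$. Testing the first inequality of \eqref{eq:sub} with $h-\bar h$ therefore gives
\[
\int_{D_\rho}|\pr(h-\bar h)|^2\leq o(1)\big(e(\rho)+\rho^{n-2+\alpha}\big).
\]
Hence, for $0<\lambda<1$,
\[
e(\lambda\rho)\leq C(\lambda^n+o(1))\,e(\rho)+o(1)\rho^{n-2+\alpha}.
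\]
Iterating with a fixed small $\lambda$ gives $e(\rho)\leq o(1)\rho^{n-2+\alpha}$. By Morrey's lemma, $[h]_{C^{0,\beta}}=o(1)$ on $B_{1/100}(x_i)$. So $u$ is an $\eps$-chart on this ball for large $i$, which is a contradiction.
\end{proof}

\subsection{The regular part of a limit}\label{sec:regular}
Fix a small $\eps_0\leq c_0$ and put $\eta_0=\eta(\eps_0)$. Let $X$ be a limit of manifolds $N_i\in\NN(\delta_0,R)$. We call $x\in X$ \emph{regular} if its density exceeds $1-\eta_0$, and \emph{singular} otherwise.

If $x$ is regular and $x_i\to x$, then $r_{\eps_0}(x_i)$ is bounded below, by volume convergence and Proposition \ref{prop:eps}. Conversely, such a lower bound gives a chart about $x$ with a H\"older continuous metric, so that $x$ has density $1$.

Thus the regular set is an open $C^{1,\beta}$-manifold with a $C^{0,\beta}$-metric. By Schauder estimates, bounded harmonic functions, and in particular transition maps, are bounded in $C^{1,\beta}$ in these charts and subconverge in $C^1$. The usual patching argument \cite[Chapter 11]{Pet} gives embeddings $\Phi_i$ of any compact subset of the regular set into $N_i$, such that $\Phi_i^*g_i$ converges uniformly.

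\begin{lemma}\label{lem:flat}
The regular set of any $X\in\LL$ is smooth and Ricci-flat.
\end{lemma}

\begin{proof}
In $\eps_0$-charts the matrices $h_i$ converge uniformly to some $h$. By \eqref{eq:sub} they are bounded in $W^{1,2}_{loc}$, and $\Delta h_i$ is bounded in $L^1_{loc}$. Testing with $\chi^2(h_i-h)$, where $\chi$ is a cut-off function, shows that the convergence is strong in $W^{1,2}_{loc}$.

We can therefore pass to the limit in \eqref{eq:bochner}, with the Hessians expressed through \eqref{eq:chris}. The Ricci term tends to $0$ in $L^1$. So $h$ is a continuous weak solution of a diagonal elliptic system with quadratic growth in the gradient. Such solutions are smooth \cite{Gia}. The limit coordinates are harmonic, and comparison with \eqref{eq:bochner} gives $\Ric=0$.
\end{proof}

\section{Rigidity of the limit spaces}\label{sec:rig}

We rule out three kinds of singularity:
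\begin{itemize}
\item Section \ref{sec:c2}: those of codimension at most two;
\item Section \ref{sec:c3}: those of codimension three;
\item Section \ref{sec:c4}: those of codimension four that lie inside the mirror.
\end{itemize}

\subsection{Codimension two}\label{sec:c2}

\begin{proposition}\label{prop:c2}
If $X\in\LL$ splits off $\R^{n-2}$, then $X=\R^n$.
\end{proposition}

\begin{proof}
A complete flat surface with quadratic area growth is the plane. By Lemma \ref{lem:flat}, it therefore suffices to show that every $x\in X$ is regular. Let $(N_i,x_i)$ be a flattening sequence converging to $(X,x)$. Let $u=u_i:B_8(x_i)\to\R^{n-2}$ be harmonic maps converging to the projection.

\smallskip
\noindent{\bf Step 1: most level sets are good at all scales.} The gradients of $u$ are bounded on $B_4(x_i)$, and $h_u\to I$ there in $L^1$. Testing \eqref{eq:bochner} with a cut-off function of bounded Laplacian gives $\int_{B_3}|\Hess u|^2\to0$. Since $\nabla^*\nabla du^a=-\Ric(\nabla u^a,\cdot)$, we have
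\[
\Delta J_\ell\geq-C(|\Hess u|^2+|\Ric|).
\]
So the negative part of $\Delta J_\ell$ has mass $o(1)$ on $B_3$. For a cut-off function $\chi$ we also have $\int\chi\,\Delta J_\ell=\int(J_\ell-1)\Delta\chi\to0$. Hence
\begin{equation}\label{eq:mass}
|\Delta J_\ell|(B_2(x_i))\to0\qquad\text{for }\ell\leq n-2.
\end{equation}

Fix a small $\tau$, and let $\eta$ be given by Lemma \ref{lem:trans}. Call $y\in B_1(x_i)$ \emph{bad} if the inequality in (b) fails at $y$ for some $r\leq1$ and some $\ell$. For bad $y$, choose such a radius $r=r_y$ and index $\ell$ so that (b) holds on $[2r,1]$. By \eqref{eq:mass}, $\sup_yr_y\to0$.

Lemma \ref{lem:trans} gives $E(y,10r)\leq\tau$. Let $A=A(y,10r)$, and let $a_1,\dots,a_{n-2}$ be the diagonal entries of $A^{-1}$. They satisfy $a_j^2\leq G_{jj}\leq C$. By (R2), $Au$ is $C$-Lipschitz on $B_{5r}(y)$. Therefore
\[
|u(B_{5r}(y))|\leq Cr^{n-2}a_1\cdots a_{n-2}\leq Cr^{n-2}a_1\cdots a_\ell.
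\]
By \eqref{eq:compare}, $\fint_{B_r(y)}J_\ell\geq c\,a_1\cdots a_\ell$ if $\tau$ is small. Since (b) fails at $r$, we obtain
\[
|u(B_{5r}(y))|\leq Cr^{-2}\int_{B_r(y)}J_\ell\leq C\eta^{-1}|\Delta J_\ell|(B_r(y)).
\]
By the Vitali covering lemma and \eqref{eq:mass}, the image of the bad set has Lebesgue measure $o(1)$.

There are regular points arbitrarily close to $x$. Near each of them, $u_i$ converges in $C^1$ to a submersion, so its image contains a fixed ball. We now let $\tau\to0$ slowly. We obtain points $y_i\to x$ and numbers $\tau_i\to0$ such that the level sets $\Sigma_i=\{u_i=u_i(y_i)\}\cap B_1(x_i)$ satisfy
\begin{equation}\label{eq:slice}
E(z,r)\leq\tau_i\qquad\text{for all }z\in\Sigma_i,\ r\leq1.
\end{equation}

\noindent{\bf Step 2: choice of a blow-up point.} Put
\[
\varrho(z):=\sup\{r\leq1:\ \vt(z,s)>1-\eta_0\text{ for all }s<r\}.
\]
This function has a positive lower bound on each $N_i$. Proposition \ref{prop:eps} gives $r_{\eps_0}\geq\eta_0\varrho$. Suppose that $x$ is singular. Then $\varrho(y_i)\to0$. Put $L_i=\varrho(y_i)^{-1/2}$.

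Starting at $z=y_i$, replace $z$ by a point of $\Sigma_i\cap B_{L_i\varrho(z)}(z)$ at which $\varrho<\varrho(z)/2$, for as long as such a point exists. The process stops, and the total displacement is at most $2\varrho(y_i)^{1/2}$. The final point $z_i$ and the radius $\varrho_i=\varrho(z_i)\to0$ satisfy
\begin{equation}\label{eq:pick}
\vt(z_i,\varrho_i)=1-\eta_0,\qquad\varrho\geq\varrho_i/2\quad\text{on }\Sigma_i\cap B_{L_i\varrho_i}(z_i).
\end{equation}

\noindent{\bf Step 3: the contradiction.} Rescale so that $\varrho_i$ becomes $1$, and let $(Z,z)\in\LL$ be the limit. By \eqref{eq:slice} and \eqref{eq:compare}, the normalised maps $\varrho_i^{-1}A(z_i,\varrho_i)(u_i-u_i(z_i))$ converge to an entire harmonic map $w$ with $h_w=I$. By (R4), $Z=\R^{n-2}\times Z'$ and $w$ is the projection.

The sets $\Sigma_i$ converge to a nonempty closed subset $\Sigma\subset\{0\}\times Z'$. By \eqref{eq:pick}, it consists of regular points. Near these points the normalised maps converge in $C^1$ to a submersion. So $\Sigma$ is open in $\{0\}\times Z'$, by the implicit function theorem. Since $Z'$ is connected, $\Sigma=\{0\}\times Z'$.

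Thus every point of $Z$ is regular, and $Z=\R^n$ by the first sentence of the proof. But $\vt(z,1)=1-\eta_0$ by \eqref{eq:pick} and volume convergence. This is a contradiction.
\end{proof}

\subsection{Codimension three}\label{sec:c3}

\begin{proposition}\label{prop:c3}
If $X=\R^{n-3}\times C(Y)\in\LL$, then $X=\R^n$.
\end{proposition}

\begin{proof}
By (R5) and Proposition \ref{prop:c2}, $X$ is regular away from $\R^{n-3}\times\{o\}$. It is Ricci-flat there, so $Y$ is a round $S^2$ or $\R P^2$.

Let $(N_i,x_i)$ converge to $(X,(0,o))$, and let $u_i$ be harmonic maps converging to the projection onto $\R^{n-3}$. Let $b$ be the distance to $\R^{n-3}\times\{o\}$. Choose continuous functions $b_i\to b$ on $B_3(x_i)$ that equal $b\circ\Phi_i^{-1}$ on the image of $\{1/2\leq b\leq2\}\cap B_2$. By Sard's theorem there are regular values $s_i\to0$ of $u_i$.

For large $i$, the set $\{u_i=s_i,\ b_i\leq1\}\cap B_2(x_i)$ is a compact $3$-manifold. By $C^1$-convergence, its boundary is diffeomorphic to $Y$. The boundary of a compact $3$-manifold has even Euler characteristic, so $Y=S^2$.
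\end{proof}

If $X=\R^{n-4}\times C(Y)\in\LL$, then $X$ is regular away from $\R^{n-4}\times\{o\}$, by (R5) and Proposition \ref{prop:c3}. So $Y$ is an Einstein $3$-manifold with $\Ric=2g$. That is,
\begin{equation}\label{eq:spaceform}
Y=S^3/\Gamma,\qquad\Gamma\subset O(4)\text{ acting freely on }S^3.
\end{equation}

\subsection{Codimension four inside the mirror}\label{sec:c4}

\begin{proposition}\label{prop:c4}
Let $(N_i,x_i)$ be a flattening sequence of mirrored manifolds with $x_i\in F_i$. Suppose that the limit $X$ is a cone with vertex $\lim x_i$ and that $X\neq\R^n$. Then the vertices fixed by the limit involution $\iota$ form a Euclidean subspace of dimension at most $n-5$. In particular, this situation does not occur for $n\leq4$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:c3}, the vertices form a Euclidean space of dimension at most $n-4$, on which $\iota$ acts isometrically. If the claim fails, this space has dimension $n-4$ and is fixed pointwise. Then $X=\R^{n-4}\times C(Y)$, with $Y$ as in \eqref{eq:spaceform} and $\Gamma\neq1$. Moreover, $\iota$ is induced by an isometric involution $\sigma$ of $Y$.

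The signed distance $\zeta_i$ to $F_i$ is $1$-Lipschitz and odd, and $d(y,\iota_iy)=2|\zeta_i(y)|$. Its limit $\zeta$ has the same properties. In particular, every fixed point of $\iota$ is a limit of points of $F_i$. At a regular fixed point, the charts with property (h3) converge to a chart in which $\iota$ is a reflection. Hence $\sigma\neq\mathrm{id}$.

On $\{0\}\times Y$, the function $\zeta$ therefore takes both signs and vanishes exactly on the fixed set of $\sigma$. So this fixed set disconnects $Y$, and it must have a two-dimensional component. Lift $\sigma$ so that the lift fixes a point above this component. The lift is the reflection $\sigma_e$ of $S^3$ in a hyperplane $e^\perp$, and it normalises $\Gamma$.

For $\gamma\in\Gamma$, the element
\[
\gamma\sigma_e\gamma^{-1}\sigma_e=\sigma_{\gamma e}\sigma_e
\]
belongs to $\Gamma$ and fixes every vector orthogonal to $e$ and $\gamma e$. It is therefore the identity, so $\gamma e=\pm e$. Since $\Gamma$ acts freely, $\Gamma=\{\pm1\}$ and $Y=\R P^3$. But then the fixed set of $\sigma$ consists of a projective plane and one point, and its complement is connected. This is a contradiction.
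\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{The covering estimate for closed manifolds}

\begin{theorem}\label{thm:closed}
Let $\eps,\gamma\in(0,1)$, $N\in\NN(\delta_0,r)$, $x\in N$ and $s\leq r$. Every $s$-sep\-a\-rated subset of $\{r_\eps<s\}\cap B_r(x)$ has at most $C(r/s)^{n-4+\gamma}$ points. If $N$ is mirrored and the subset lies in $F$, it has at most $C(r/s)^{n-5+\gamma}$ points. Here $C=C(n,v,\alpha,\eps,\gamma)$.
\end{theorem}

\begin{proof}
Scale so that $r=1$. Let $\mathcal E$ be the set $\{r_\eps<s\}\cap B_1(x)$, or its intersection with $F$. Put $m=n-4$ or $m=n-5$ according to the case.

Fix $\lambda\in(0,1/10)$, to be chosen below. Let $k$ be the largest integer with $\eta(\eps)\lambda^k>s$. We may assume $k\geq1$, since otherwise the estimate is trivial. By Proposition \ref{prop:eps},
\begin{equation}\label{eq:deficit}
\vt(y,\lambda^j)<1-\eta(\eps)\qquad\text{if }y\in\mathcal E,\ j\leq k\text{ and }\delta_0\lambda^{j\alpha}\leq\eta(\eps).
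\end{equation}

Let $P$ be a large integer. Call an index $j$ \emph{good for $y$} if $j\geq2P$ and
\[
|\vt(y,\lambda^{j+P})-\vt(y,\lambda^{j-P})|\leq1/P.
\]
By \eqref{eq:mono}, the sequence $\vt(y,\lambda^j)$ has total variation at most $C$. So at most $L=CP^2$ indices are not good for $y$.

\smallskip
\noindent{\bf Claim.} \emph{If $P$ is large in terms of $n,v,\alpha,\eps,\lambda$, the following holds whenever $y\in\mathcal E$ and $j\leq k$ is good for $y$. We have $m\geq0$, and the points of $\mathcal E\cap B_{\lambda^j}(y)$ for which $j$ is good are covered by $C_0\lambda^{-m}$ balls of radius $\lambda^{j+1}/2$. Here $C_0=C_0(n)$.}

Suppose not, and take counterexamples with $P\to\infty$. Rescaling $\lambda^j$ to $1$ gives a flattening sequence. By \eqref{eq:mono} and (R5), its limit is a cone, and all limits of points for which $j$ is good are vertices. In the mirrored case these vertices are fixed by $\iota$. By \eqref{eq:deficit}, the cone is not $\R^n$. By Propositions \ref{prop:c3} and \ref{prop:c4}, these vertices lie in a Euclidean subspace of dimension at most $m$. The closed unit ball of that subspace is covered by $C_0\lambda^{-m}$ balls of radius $\lambda/4$. This contradiction proves the claim.
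\smallskip

If $m<0$ and $\mathcal E\neq\emptyset$, the claim gives $k\leq L$. So $\mathcal E$ is empty for small $s$, and the theorem follows in this case.

Let $m\geq0$. Divide $\mathcal E$ into at most $(k+1)^L$ classes, according to which indices $j<k$ are good. Cover each class successively by balls of radii $\lambda^j$ centred in the class. A good index multiplies the number of balls by at most $C_0\lambda^{-m}$, and any other index multiplies it by at most $C\lambda^{-n}$. So $\mathcal E$ is covered by
\[
C(k+1)^L(C\lambda^{-n})^L(C_0\lambda^{-m})^k
\]
balls of radius $\lambda^k$. Choose $\lambda$ with $C_0\leq\lambda^{-\gamma/2}$. Since $\lambda^k$ is comparable to $s$, the theorem follows.
\end{proof}

\subsection{Smoothing the double}\label{sec:smooth}
Let $M$ satisfy $|B_r|\geq vr^n$ for $r\leq1$. Assume that, for some $R\leq1$,
\begin{equation}\label{eq:adm}
\mu(r)\leq\delta_1(r/R)^\alpha\qquad\text{for all }r\leq R,
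\end{equation}
where $\delta_1=\delta_1(n,v,\alpha)$ is fixed below.

Near the mirror, the metric of $\hat M$ is $dt^2+g_{|t|}$. For small $\tau$, replace $|t|$ by a smooth even function $\phi_\tau\geq0$ that equals $|t|$ for $|t|\geq\tau$ and satisfies $|\phi_\tau'|\leq1$ and $|\phi_\tau''|\leq C/\tau$. This gives a smooth mirrored manifold $N_\tau$. Its metric converges uniformly to that of $\hat M$ as $\tau\to0$. The only unbounded term in its curvature contains $\phi_\tau''\,\pr_tg_t$. Hence, at a point $(y,t)$ with $y\in\pr M$ and $|t|\leq\tau$,
\[
|\Ric|\leq C\tau^{-1}|\Theta|(y)+C_M,
\]
where $C_M$ depends on $M$ but not on $\tau$.

Consider a ball of radius $r\leq R/4$ in $N_\tau$. Its part outside the collar $\{|t|\leq\tau\}$ folds into a ball of radius $2r$ in $M$. Its part inside the collar has height at most $C\min\{r,\tau\}$ and projects into a ball of radius $3r$. Therefore
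\[
r^{2-n}\int_{B_r}|\Ric|\leq C\mu(3r)+C_M\tau r.
\]
We choose $\delta_1$ so that $N_\tau\in\NN(\delta_0,R/4)$ for all small $\tau$, with $v/2$ in place of $v$.

Suppose that a point has an $(\eps/2)$-chart of radius $2s$ in $N_\tau$ for a sequence $\tau\to0$. By Schauder estimates, these charts converge to an $\eps$-chart in $\hat M$ on every smaller ball. So a finite $s$-separated subset of $\{r_\eps<s\}$ in $\hat M$ is, for small $\tau$, an $(s/2)$-separated subset of $\{r_{\eps/2}<3s\}$ in $N_\tau$. Hence Theorem \ref{thm:closed} holds on $\hat M$, with another constant, for radii $r\leq R/8$.

We claim that \eqref{eq:adm} also implies
\begin{equation}\label{eq:area}
|B_r(x)|\leq Cr^n,\qquad\HH^{n-1}(\pr M\cap B_r(x))\leq Cr^{n-1}\qquad\text{for }r\leq2R,
\end{equation}
with $C=C(n,v,\alpha)$.

Let first $r\leq R/8$. The volume bound comes from Proposition \ref{prop:kato}. For the area bound, take $\eps=\gamma=1/2$. If $y\in\pr M$ and $r_\eps(y)\geq s$, then (h1) and (h3) give $\HH^{n-1}(\pr M\cap B_s(y))\leq Cs^{n-1}$. The points of $\pr M\cap B_r(x)$ with $2^{-j}r\leq r_\eps<2^{1-j}r$ are covered by $C2^{j(n-5+\gamma)}$ such balls of radius $2^{-j}r$. So they have area at most $C2^{-j(4-\gamma)}r^{n-1}$, and these bounds are summable. The points with $r_\eps\geq r$ have area at most $Cr^{n-1}$. The set $\{r_\eps=0\}$ is $\HH^{n-1}$-null by the covering estimate.

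Finally, the two-sided volume bounds show that a ball of radius $2R$ is covered by $C$ balls of radius $R/8$. This proves \eqref{eq:area}.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:v2}]
Choose $R\leq1$ with $\Lambda R^\alpha\leq\delta_1$, so that \eqref{eq:adm} holds. A unit ball is covered by a controlled number of balls of radius $R/8$. Parts (1) and (2) now follow from Section \ref{sec:smooth}. If $n=4$, take $\gamma=1/2$. For small $s$, the bound $Cs^{1/2}$ in (1) is less than $1$, which proves (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:LpLq}]
Call $R\leq1$ \emph{admissible} if \eqref{eq:adm} holds. Since $M$ is smooth and compact, $\mu(r)\leq C_Mr$, so all small $R$ are admissible. Let $R\leq1/2$ be admissible. By \eqref{eq:area} and H\"older's inequality,
\[
\mu(r)\leq C\Lambda\big(r^{2-n/p}+r^{1-(n-1)/q}\big)\leq C\Lambda r^\alpha\qquad\text{for }r\leq2R.
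\]
The constant $C$ depends neither on $R$ nor on $M$. So $2R$ is admissible as long as $C\Lambda(2R)^\alpha\leq\delta_1$. Repeated doubling of $R$ produces an admissible $R\geq c(n,p,q,v,\Lambda)$. Then \eqref{eq:area} holds for all $r\leq1$ with a controlled constant, and H\"older's inequality gives \eqref{eq:morrey}.
\end{proof}

\begin{proof}[Proof of parts (1) and (2) of Theorem \ref{thm:v1}]
By Proposition \ref{prop:LpLq} and Section \ref{sec:smooth}, there are smoothed doubles $N_i\in\NN(\delta_0,R)$ of the $M_i$, with $R$ fixed, whose metrics differ from those of $\hat M_i$ by a factor $1+o(1)$. Pass to a limit $\hat X$, with limit signed distance $\zeta$ to the mirror. Then $M_i\to X=\{\zeta\geq0\}$ and $\pr M_i\to X_\pr=\{\zeta=0\}$.

Let $S$ be the set of singular points of $\hat X$ that lie in $X$. Part (1) follows from Section \ref{sec:regular}, where we use charts with property (h3) along the mirror. If $x\in S$ and $x_i\to x$, then $r_{\eps_0}(x_i)\to0$. If also $x\in X_\pr$, we may take $x_i\in F_i$. So Theorem \ref{thm:closed} bounds the upper Minkowski dimension of bounded subsets of $S$ by $n-4$, and that of bounded subsets of $S\cap X_\pr$ by $n-5$.
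\end{proof}

\section{Finiteness in dimension four}\label{sec:fin}

Let $n=4$, and let $X$ be a limit of manifolds $N_i\in\NN(\delta_0,R)$. By \eqref{eq:spaceform}, the tangent cones of $X$ have the form $\R^4/\Gamma$. So every density equals $1/k$ for an integer $k\leq\omega_4/v$.

Singular points are isolated. Otherwise, some tangent cone would have a point of density at most $1/2$ at unit distance from its vertex.

\begin{lemma}\label{lem:bubble}
Let $\Omega\subset X$ be a compact domain bounded by a $C^1$-hypersurface in the regular set. Let $\Omega_i\subset N_i$ be the corresponding domains, bounded by $\Phi_i(\pr\Omega)$. Along a subsequence, there are diffeomorphisms $\Omega_i\to\Omega_j$ that restrict to $\Phi_j\circ\Phi_i^{-1}$ on the boundary.
\end{lemma}

\begin{proof}
We argue by induction on $k$, where $1/k$ is the least density in $\Omega$. For $k=1$ the statement follows from Section \ref{sec:regular}. For $k>1$, it suffices to find, about each point $x$ of density $1/k$, an arbitrarily small domain for which the statement holds.

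Fix $\vt_*$ with $1/k<\vt_*<1/(k-1)$. Fix a closed ball about $x$ that contains no other singular point. Let $s_i>0$ be the least radius such that $\vt(y_i,s_i)\leq\vt_*$ for some point $y_i$ in the corresponding ball of $N_i$. By volume convergence and \eqref{eq:mono}, $s_i\to0$ and $y_i\to x$.

Let $Z\in\LL$ be the limit of $(N_i,y_i)$ rescaled by $1/s_i$. All its densities are at least $\vt_*$, hence at least $1/(k-1)$. So the induction hypothesis applies to $Z$.

Now let $t_i\to0$ with $t_i/s_i\to\infty$, and take a limit of $(N_i,y_i)$ rescaled by $1/t_i$. By \eqref{eq:mono}, its volume ratios at the base point lie in $[1/k,\vt_*]$. Its tangent cones at the base point and at infinity are flat quotients, so both have volume ratio $1/k$. Hence the limit is itself a cone $\R^4/\Gamma$ with $|\Gamma|=k$.

Consequently, for large $L$ and all large $i$, each annulus about $y_i$ at a scale $t\in[Ls_i,1/L]$ is parametrised by an annulus of such a cone. After rescaling by $1/t$, the parametrisation is as close as we wish to an isometry that preserves the radius. It also has uniform $C^{1,\beta}$-bounds in harmonic charts. So the transition maps between consecutive dyadic scales are $C^1$-close to isometries of cones.

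Composing with these isometries and interpolating, as in \cite{AC}, we obtain a single embedding
\[
\Psi_i:[Ls_i,1/L]\times S^3/\Gamma\to N_i
\]
with the same bounds at each scale. Along a subsequence, $\Gamma$ is fixed. The outer end of $\Psi_i$ converges in $C^1$ to the boundary of a small domain $D\subset X$ about $x$. The rescaled inner end converges in $C^1$ to the boundary of a domain $D'\subset Z$.

After small isotopies, $D_i$ is thus the union of $D_i'$ and a product $[0,1]\times S^3/\Gamma$, whose two ends are parametrised by the respective convergence embeddings. The diffeomorphisms $D_i'\to D_j'$ given by the induction hypothesis extend across the product, as required.
\end{proof}

\begin{proof}[Proof of part (3) of Theorem \ref{thm:v1}]
Take a sequence $M_i$ in the class with volumes at most $V$. By the lower volume bound for balls, the diameters are bounded. So the limit $X$ is compact, $S$ is finite, and $S\cap X_\pr=\emptyset$ by part (2).

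Remove small domains about the points of $S$. The remaining compact manifold with boundary embeds in $M_i$ by part (1), and the embedding takes $X_\pr$ onto $\pr M_i$. Lemma \ref{lem:bubble} identifies the removed pieces compatibly with these embeddings. So infinitely many of the $M_i$ are $C^1$-diffeomorphic to one another, and hence smoothly diffeomorphic.
\end{proof}

\appendix
\section{Optimality}\label{sec:ex}

\subsection{The dimensions}
Let $K_i$ be Ricci-flat K3 surfaces that converge to $T^4/\{\pm1\}$. For $n\geq5$, the manifolds $K_i\times T^{n-5}\times[0,1]$ are Ricci-flat and uniformly noncollapsed, and their boundaries are totally geodesic. In the limit, $\dim S=n-4$ and $\dim(S\cap X_\pr)=n-5$.

\subsection{The exponent $q$}
Remove a ball of radius $s$ from a flat torus. As $s\to0$, the norm $\|\Theta\|_{L^{n-1}}$ and the function $\mu$ stay bounded, and no ball collapses. But $r_\eps\leq Cs$ on the boundary for small $\eps$. So Theorem \ref{thm:v2}(3) fails for $\alpha=0$ and for $q=n-1$.

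\subsection{The volume condition}
Let $(\Sigma^{n-1},g_\Sigma)$ be closed and scalar-flat. On $\Sigma\times[-w,w]$ consider the metric
\[
dt^2+g_\Sigma+t^2\Ric_\Sigma.
\]
Its Ricci tensor vanishes at $t=0$, and so does the second fundamental form of that slice. So $|\Ric|$ and $|\Theta|$ are as small as we wish when $w$ is small.

For $n\geq5$ take $\Sigma_j=H_j\times S^2\times T^{n-5}$. Here $H_j$ are closed hyperbolic surfaces with areas $a_j\to\infty$ and diameters $D_j\leq C\log a_j$, see \cite{BCP}. At least $\sqrt{a_j}/\pi$ balls of radius $D_j/(2C)$ are needed to cover $H_j$. Divide all distances in $\Sigma_j$ by $D_j$, and then choose $w$ small. We obtain manifolds of bounded diameter with $|\Ric|+|\Theta|\to0$ that have no Gromov--Hausdorff convergent subsequence.

\end{document}
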